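\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Xbar}{\overline{\mathcal{X}}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Mf}{\mathfrak{M}}
\newcommand{\Nf}{\mathfrak{N}}
\newcommand{\Yf}{\mathfrak{Y}}
\newcommand{\Af}{\mathfrak{A}}
\newcommand{\Ms}{\mathsf{M}}
\newcommand{\As}{\mathsf{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
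\newcommand{\CC}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\DT}{\mathsf{DT}}
\newcommand{\PT}{\mathsf{PT}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\mov}{\mathrm{mov}}
\newcommand{\fix}{\mathrm{fix}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title{Tropical expansions and the logarithmic DT/PT correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the logarithmic DT/PT correspondence conjectured by Maulik and Ranganathan. For every smooth projective threefold with a simple normal crossings divisor, the normalised count of ideal sheaves on tropical expansions equals the count of stable pairs, for all primary and boundary insertions. No Calabi--Yau or positivity hypothesis is needed. We deduce this from a wall-crossing formula for families of threefolds over an Artin stack. The moduli stack on the wall is not quasi-smooth. We absorb its higher obstructions into a Higgs field, which makes the master space non-compact, and then show that the non-compact fixed loci contribute nothing.
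\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\noindent Let $X$ be a smooth projective threefold and $D\subseteq X$ a simple normal crossings divisor. Maulik and Ranganathan count curves in $(X|D)$ by letting the target break into tropical expansions until the curve becomes transverse to the strata \cite{MR24,MR25}. They construct two sheaf theories in this way, one from ideal sheaves (DT) and one from stable pairs (PT), and conjecture that the two differ only by the contribution of points.

\subsection{Results} We prove this conjecture. Fix a curve class $\beta$, a list $\gamma$ of cohomology classes on $X$, and a boundary condition $\delta$. The last is a cohomology class on an evaluation space built from the logarithmic Hilbert schemes of points of the components of $D$. The associated generating series are recalled in Section~\ref{sec: prelim}.

\begin{customthm}{A}[Theorem~\ref{thm: log}]\label{thm: A}
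For every simple normal crossings threefold pair $(X|D)$ and all $\beta,\gamma,\delta$,
\[ \mathsf{Z}_{\DT}(X|D;\beta,\gamma,\delta)=\mathsf{Z}_{\PT}(X|D;\beta,\gamma,\delta)\cdot \mathsf{Z}_{\DT}(X|D;0).\]
\end{customthm}

It follows that, for primary insertions, the logarithmic GW/DT and GW/PT conjectures of \cite{MR25} are equivalent, and so are the two rationality conjectures. We do not treat descendents.

The divisor may be empty, but our subject is the logarithmic statement. This does not follow from its absolute counterpart by the usual degeneration arguments, since these convert boundary conditions into descendents. Instead we cross the wall directly over the stack of expansions, using the following result. It applies to any family of threefolds as in Section~\ref{sec: setup}, and the fibres may be singular and non-compact.

\begin{customthm}{B}[Theorem~\ref{thm: family}]\label{thm: B}
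Let $\DT$ be a proper moduli space of subschemes of dimension at most one in the fibres of such a family, with embedded and isolated points in the smooth locus. Suppose that membership of $\DT$ depends only on the underlying Cohen--Macaulay curve and the cycle of remaining points. Then for every neutral class $\alpha$,
\[ \int_{[\DT]^\vir}\alpha=\sum_{k\geq 0}\int_{[P_k]^\vir}\alpha, \]
where $P_k$ parametrises a stable pair and a subscheme of length $k$ on a common fibre.
\end{customthm}

Neutral classes are introduced in Definition~\ref{def: neutral}. They include all primary and boundary insertions.

The obstacle to Theorem~\ref{thm: B} is that complexes on the wall have nonzero traceless $\Ext^3$, so the natural obstruction theory of a master space is not perfect (Example~\ref{ex: caution}). We adjoin a Higgs field, dual to $\Ext^3$. Points can then escape to infinity in the total space of the canonical bundle. We also adjoin a covector, which cancels the first Chern class of the normal complex along the walls where this happens. Section~\ref{sec: ends} proves a localisation theorem in which such walls can be discarded. The covector creates new compact walls, and these are the spaces $P_k$.

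\subsection{Context} The absolute correspondence was conjectured in \cite{PT}, and proved for Calabi--Yau threefolds using Hall algebras \cite{Bridgeland,Toda}. Stoppa and Thomas realised it as a GIT wall-crossing \cite{ST}. Toric cases are treated in \cite{MOOP,KLT}. The theories relative to a smooth divisor were constructed in \cite{LiWu}, and the geometry of tropical expansions is described in \cite{CN}. The closest earlier result to Theorem~\ref{thm: A} is the case of toric pairs \cite{MR26}. To our knowledge the general statement was open even for a nonempty smooth divisor.

Several tools are borrowed. Master spaces are due to Thaddeus \cite{Thaddeus}. The use of complete flags to simplify walls is due to Mochizuki \cite{Mochizuki}, and was applied to the DT/PT vertex in \cite{KLT}. Our Higgs field is a $p$-field in the sense of Chang and Li \cite{ChangLi}, and its virtual class is a topological form of Kiem--Li cosection localisation \cite{KiemLi}. Representing virtual classes by smooth sections follows \cite{Siebert99,OhThomas}.

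\subsection{Conventions} We work over $\CC$. Homology and cohomology have rational coefficients. Projective bundles parametrise lines.

\section{Logarithmic preliminaries}\label{sec: prelim}

\noindent We collect what is needed from \cite{MR24,MR25}, using the terminology of \cite{CN}. Write $\Sigma$ for the tropicalisation of $(X|D)$.

\subsection{Expansions along graphs} A \textbf{$1$-complex} $\Gamma$ is a finite polyhedral complex of dimension at most one in $\Sigma$. It determines a tropical expansion $X_\Gamma$, usually not proper, with a component for each vertex and a divisor for each edge or ray. A vertex which merely subdivides an edge or ray gives a $\PP^1$-bundle over a surface.

A proper subscheme $Y\subseteq X_\Gamma$ of dimension at most one is \textbf{transverse} if it meets every stratum and $\operatorname{Tor}_1(\OO_Y,\OO_E)=0$ for each of these divisors $E$. In this case $\OO_Y$ is perfect and has no associated points on the divisors. It is a \textbf{tube} along a $\PP^1$-bundle component if it is pulled back there from the surface. The same terms apply to stable pairs, whose cokernels must avoid the divisors.

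\begin{definition}
A \textbf{family of $1$-complexes} consists of a finite cone complex $\Delta$ and an open subdivision $\Upsilon\to\Sigma\times\Delta$, combinatorially flat and reduced over $\Delta$, whose fibres $\Upsilon_t$ are $1$-complexes. Over the interior of each cone, some subdividing vertices are designated as \textbf{tube vertices}. Erasing them from $\Upsilon_t$ leaves a $1$-complex $\Gamma_t$, and we require $t\mapsto\Gamma_t$ to be injective.
\end{definition}

Let $B$ be the Artin fan of $\Delta$ and $\Xc\to B$ the associated family of expansions. A transverse subscheme or pair on a fibre is \textbf{stable} if it is a tube along precisely the designated components.

\begin{theorem}[\cite{MR24,MR25}]\label{thm: MR}
Fix $\beta$ and a holomorphic Euler characteristic $n$.
\begin{enumerate}
\item Up to combinatorial type, only finitely many $\Gamma$ carry a transverse subscheme or pair with these invariants which is nowhere a tube. These, together with any finite set of further types, are contained in a family of $1$-complexes.
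\item For such a family, stable subschemes and stable pairs form proper Deligne--Mumford stacks $\DT_{\beta,n}$ and $\PT_{\beta,n}$, open in the relative Hilbert scheme and the relative space of stable pairs. They have perfect obstruction theories over $B$ with tangent complex $\RHom(I,I)_0[1]$, where $I$ is the ideal sheaf or the complex of the pair.
\item For a sufficiently fine family, intersecting with the boundary divisors gives a morphism $\ev$ to any chosen model of the evaluation space. The integrals below do not depend on the family.
\end{enumerate}
\end{theorem}

If $F$ is the universal one-dimensional sheaf, the primary insertion $\tau_0(\gamma_i)$ is the fibre integral of $\ch_2(F)\gamma_i$. Put
\[ \mathsf{Z}_{\DT}(X|D;\beta,\gamma,\delta)=\sum_n q^n\int_{[\DT_{\beta,n}]^\vir}\ev^\star\delta\cdot\prod_i\tau_0(\gamma_i), \]
and define $\mathsf{Z}_{\PT}$ in the same way. The spaces are empty for $n\ll0$, and $\DT_{0,k}$ has virtual dimension zero.

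\subsection{Refinements} To \textbf{refine} a family is to subdivide $\Delta$ and $\Upsilon$ and pass to finite index sublattices in $\Delta$. New vertices are declared to be tube vertices. Call a family \textbf{projective} if $\Delta$ is a subcomplex of an orthant, and $\Upsilon$ is a subcomplex of a projective subdivision $\overline\Upsilon$ of $\Sigma\times\Delta$ which is combinatorially flat and reduced over $\Delta$. Then $B$ is open in some $[\mathbb{A}^N/\Gm^N]$, and $\Xc$ is open in a flat projective family $\Xbar\to B$.

\begin{lemma}\label{lem: refine}
Every family has a projective refinement. It can be chosen to refine finitely many given subdivisions of subcomplexes of $\Delta$ and of $\Sigma\times\Delta$.
\end{lemma}

\begin{proof}
This is combinatorial flattening \cite{AK}. Choose a projective subdivision of $\Sigma\times\Delta$ refining all the data. Subdivide $\Delta$ into a simplicial complex in which the image of every cone is a union of cones, and pull back the family. Finally, replace the lattices of $\Delta$ by those spanned by sufficiently divisible multiples of the ray generators. Both base changes preserve projectivity.
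\end{proof}

\subsection{Siebert's formula} Let $M$ be a Deligne--Mumford stack embedded in a smooth one, and let $c_F(M)$ be its Fulton class. If $M$ has a perfect obstruction theory with a global resolution and virtual tangent bundle $\TT$, then \cite{Siebert04}
\begin{equation}\label{eqn: Siebert} [M]^\vir=\{c(-\TT)\cap c_F(M)\}_{\rk\TT}.\end{equation}
Our stacks are quotients of quasi-projective schemes by linearised actions, so these hypotheses hold. We may therefore identify virtual classes by comparing virtual tangent bundles in $K$-theory.

\section{Pairs on the wall}

\noindent We construct a stack containing both ideal sheaves and stable pairs, and a master space over it.

\subsection{Setup}\label{sec: setup} Let $B$ be a smooth stack which is the quotient of a quasi-projective scheme by a linearised action of a reductive group. Let $\pi\colon\Xbar\to B$ be flat and projective, with relatively ample line bundle $L$. Fix open substacks
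\[ \Xc^\circ\subseteq\Xc\subseteq\Xbar \]
such that $\Xc\to B$ is Gorenstein of relative dimension three and $\Xc^\circ\to B$ is smooth. Write $\omega=\omega_{\Xc/B}$.

\begin{definition}
A pair $s\colon\OO\to F$ on a fibre is \textbf{admissible} if:
\begin{itemize}
\item $F$ is a perfect coherent sheaf of dimension at most one, supported in $\Xc$;
\item $\coker s$ and the maximal zero-dimensional subsheaf $\Tors F$ are supported at finitely many points of $\Xc^\circ$.
\end{itemize}
Its \textbf{shadow} is $(C,\zeta)$, where $\OO_C$ is the image of $\OO\to F/\Tors F$, and $\zeta$ is the sum of the zero-cycles of $\Tors F$ and of $(F/\Tors F)/\OO_C$.
\end{definition}

Admissibility is an open condition. Fix a Hilbert polynomial, and an open substack $\DT$ of the stack of admissible pairs with $s$ surjective. We assume:
\begin{enumerate}[(i)]
\item $\DT$ is a proper Deligne--Mumford stack;
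\item with each subscheme, $\DT$ contains all those with the same shadow.
\end{enumerate}
Let $\Mf$ be the stack of admissible pairs whose shadow occurs in $\DT$, and let $\PT\subseteq\Mf$ be the locus where $\Tors F=0$. Let $P_k$ be the stack of triples $(F',s,Y)$, where $(F',s)$ is admissible with $\Tors F'=0$, the subscheme $Y\subseteq\Xc^\circ$ has length $k$ and lies in the same fibre, and $(F'\oplus\OO_Y,(s,0))\in\Mf$. Thus $P_0=\PT$. We give $P_k$ the sum of the usual obstruction theories of its two factors over $B$.

Since $\chi(\OO_C)$ is bounded below in a fixed degree, our pairs form a bounded family. Replacing $L$ by a power, we assume that each $F\otimes L$ is globally generated and that $H^1(\OO_C\otimes L)=H^1(\OO_C\otimes L\otimes\omega)=0$. The same vanishing then holds for every subsheaf of $F$ containing $s$. We obtain vector bundles
\[ \Vc=\pi_\star(F\otimes L),\qquad \Vc'=\pi_\star(F\otimes L\otimes\omega).\]
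Treating connected components separately, we assume that they have constant ranks $v$ and $v'$, and that $\DT$ has constant virtual dimension $d$. The Quot scheme construction presents $\Mf$ as a linearised quotient of a quasi-projective scheme. In particular it has the resolution property.

\begin{proposition}\label{prop: gms}
The stack $\Mf$ is open in the stack of pairs. It has a good moduli space $Z$ relative to $B$, and $Z$ is a proper Deligne--Mumford stack.
\end{proposition}

\begin{proof}
Let $\Mf^+$ be the stack of all admissible pairs with the given Hilbert polynomial, and work over an affine chart of $B$. By \cite[Theorem~A]{AHLH}, it has a separated good moduli space if it is $\Theta$-reductive and S-complete. Each condition asks that a family over a certain punctured stack extend uniquely across the puncture. Both hold for the stack of coherent sheaves \cite[Section~7]{AHLH}, and hence for the stack of all pairs, which is affine over it. We must check that the added fibre is admissible.

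That fibre is the associated graded of a filtration $F_{\geq j}$ of an admissible pair, with $s\in F_{\geq0}$. We claim that its pieces of nonzero degree are zero-dimensional. For $\Theta$-reductivity, they are flat limits of the corresponding pieces of an admissible graded pair. For S-completeness, the fibre is also the associated graded of a second admissible pair, with the opposite grading, and in each filtration the pieces of negative degree are subquotients of $\coker s$. This proves the claim. So $F_{\geq1}\subseteq\Tors F$, while $F/F_{\geq0}$ is a quotient of $\coker s$. Hence the graded pair is admissible, with the same shadow.

The good moduli spaces descend to a separated representable morphism $Z^+\to B$. Every pair degenerates to the sum of $(\OO_C,1)$ and the skyscraper sheaves prescribed by $\zeta$, and filtrations preserve shadows. So the points of $Z^+$ are the shadows. By the Hilbert--Mumford criterion, the locus where $s$ is surjective is the semistable locus for $\det\Vc$. It is therefore proper over $Z^+$. It also surjects onto $Z^+$, since the ideal of $C$ has a quotient with any prescribed zero-cycle.

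By (ii), $\DT$ is thus the preimage in this locus of an open substack $Z\subseteq Z^+$, and $\Mf$ is the preimage of $Z$ in $\Mf^+$. As $\DT\to Z$ is proper and surjective, (i) shows that $Z$ is proper. Its stabilisers are proper and affine, hence finite.
\end{proof}

\subsection{Obstructions and Higgs fields} Write $I=[\OO\to F]$, in degrees $0$ and $1$. A \textbf{Higgs field} on a pair is a homomorphism $\varphi\colon F\to F\otimes\omega$ with $\varphi s=0$. It factors through $\coker s$, so its image is zero-dimensional. Let $\Nf\to\Mf$ be the stack of pairs with a Higgs field.

\begin{proposition}\label{prop: obstruction}
The stack $\Mf$ has an obstruction theory $\mathbb{E}$, perfect of amplitude $[-2,1]$, whose dual has class
\[ \TT_\Mf=T_B+\RHom(I,I)_0[1]. \]
Moreover $\Nf=\operatorname{Spec}\operatorname{Sym}h^2(\mathbb{E}^\vee)$.
\end{proposition}

\begin{proof}
The derived stack of perfect complexes on $\Xbar/B$ with trivialised determinant has relative tangent complex $\RHom(I,I)_0[1]$ \cite{STV}. To pull back its obstruction theory, we check that $(F,s)\mapsto I$ is formally \'etale, as in \cite{PT}.

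Let $I_A$ be a deformation of $I$ over an Artinian ring, with trivialised determinant. Off the support of $F$ this identifies $I_A$ with $\OO$. Outside a finite set $J$, the complex $I$ is an ideal of projective dimension at most one. There the maximal minors of a local presentation extend the identification to a map $I_A\to\OO$. Now consider the triangle $\OO\to I^\vee\to F^\vee[1]$. The sheaf $\OO$ has depth three, and $F^\vee[1]$ begins in degree one with the pure sheaf $\mathcal{E}xt^2(F,\OO)$. So $H^i_J(I^\vee)=0$ for $i\leq1$, and $H^i_{\operatorname{supp}F}(I^\vee)=0$ for $i\leq0$. By d\'evissage the map $I_A\to\OO$ extends over $J$ and is unique. Its cone is a flat deformation of $F$. This inverts the passage from deformations of pairs to deformations of complexes.

The traceless complex $R\mathcal{H}om(I,I)_0$ is supported on $\operatorname{supp}F\subseteq\Xc$. By Serre duality, the relative part of $\mathbb{E}$ is therefore $\RHom(I,I\otimes\omega)_0[2]$. The negative $\Ext$ groups vanish, because an ideal has no zero-dimensional subsheaves. This gives the amplitude.

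It remains to identify $\Hom(I,I\otimes\omega)_0$ in families. The trace of such a map agrees with the composite $I\to I\otimes\omega\to\omega$ off the support of $F$, and hence everywhere. Since $\Hom(I,\omega[-1])=0$, we get
\[ \Hom(I,I\otimes\omega)_0=\Hom(I,F\otimes\omega[-1])=\{\varphi\colon F\to F\otimes\omega\mid\varphi s=0\}.\qedhere\]
\end{proof}

\begin{example}\label{ex: caution}
On a smooth threefold $X$, consider the locus of pairs $(\OO_x,0)$. We have $\Ext^i(\OO_x,\OO_x)=\Lambda^iT_xX$. A formal application of localisation would assign to this locus the class $c_3(\Lambda^2T)/c_1(\Lambda^3T)=(c_1c_2-c_3)/c_1$, which has no meaning.
\end{example}

The stack $\Nf$ has a relative good moduli space $N_0$, which is an affine cone over $Z$. If $\varphi$ is nilpotent, the filtration by the kernels of its powers degenerates it to zero. So points with nilpotent Higgs field map to the vertex $Z\subseteq N_0$.

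\subsection{Stability} Let $\Fl\to\Mf$ be the bundle of complete flags $V_\bullet$ in $\Vc$, and let
\[ \PP=\PP(\Vc'^\vee\oplus\OO^{v+1})\to\Mf, \]
with points $[w:\lambda]$ and hyperplane class $h$. A \textbf{decorated pair} is a point of
\[ \Yf=\{w\circ\varphi=0\}\subseteq\Nf\times_\Mf\PP\times_\Mf\Fl,\]
where $\varphi$ is viewed as a map $\Vc\to\Vc'$. We say that $w$ kills a subsheaf $F_1\subseteq F$ if it vanishes on $H^0(F_1\otimes L\otimes\omega)$. Since $H^1(\ker\varphi\otimes L)=0$, on a decorated pair $w$ kills $\im\varphi\otimes\omega^{-1}$.

A \textbf{subobject} of a decorated pair is a nonzero zero-dimensional $\varphi$-invariant subsheaf $Q\subseteq F$. Set $\epsilon(Q)=0$ if $w$ kills $Q$, and $\epsilon(Q)=1$ otherwise. A \textbf{quotient} is a nonzero $\varphi$-invariant quotient $F\to Q$ which annihilates $s$. Set $\epsilon(Q)=1$ if $\lambda=0$ and $w$ kills the kernel, and $\epsilon(Q)=0$ otherwise. In both cases $H^0(Q\otimes L)$ inherits a flag, with a set of jumps $J(Q)\subseteq\{1,\dots,v\}$.

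Choose rational numbers $\theta_1>\dots>\theta_v$ and $A>0$, and put $\theta^t(J)=\sum_{i\in J}(\theta_i+t)$. For $J\neq\emptyset$ and $\epsilon\in\{0,1\}$, let $t_{J,\epsilon}$ solve $\theta^t(J)=A\epsilon$. We take the data generic and $A$ large, so that the $t_{J,\epsilon}$ are distinct and $\theta_v+t_{J,1}>0$ for all $J$.

The rational line bundle $\mathcal{L}_t=\OO(A)\otimes\bigotimes_i(V_i/V_{i-1})^{-\theta_i-t}$ is ample relative to $\Nf$. \'Etale locally on its good moduli space, and over a chart of $B$, the stack $\Nf$ is a quotient of an affine scheme by a reductive group \cite{AHR}. So ordinary GIT applies relative to $N_0$. The Hilbert--Mumford weight of a $\varphi$-invariant filtration is
\[ \sum_{j>0}\bigl(A\epsilon-\theta^t\circ J\bigr)(F_{\geq j})+\sum_{j\leq0}\bigl(\theta^t\circ J-A\epsilon\bigr)(F/F_{\geq j}).\]
Hence a decorated pair is \textbf{$t$-semistable} if and only if
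\begin{equation}\label{eqn: stability}
\theta^t(J(Q))\leq A\epsilon(Q)\ \text{ for all subobjects},\qquad \theta^t(J(Q))\geq A\epsilon(Q)\ \text{ for all quotients}.
\end{equation}

\begin{lemma}\label{lem: stabiliser}
The stabiliser over $B$ of a $t$-semistable decorated pair is trivial or $\Gm$. In the second case $F=F'\oplus Q$ with $s\in F'$, the group scales $Q$, and $t=t_{J(Q),\epsilon(Q)}$.
\end{lemma}

\begin{proof}
Stabilisers are open in affine spaces of endomorphisms, so they are connected. A torus in the stabiliser decomposes $F$ into weight spaces. Each summand $Q$ of nonzero weight is both a subobject and a quotient, with the same $J$ and $\epsilon$. So $t=t_{J(Q),\epsilon(Q)}$. Distinct summands have disjoint sets of jumps, so there is at most one. It follows that a reductive stabiliser is trivial or $\Gm$. Every stabiliser is conjugate to a subgroup of a reductive one, namely that of a closed semistable point.
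\end{proof}

\subsection{The master space} Fix $t_-\ll0\ll t_+$. Let $\Ms$ be the semistable locus in the $\PP^1$-bundle $\PP(\OO\oplus\det\Vc)\to\Yf$, for the twist of $\mathcal{L}_{t_-}$ by the $(t_+-t_-)$th power of its hyperplane bundle. As in \cite{Thaddeus}, it consists of:
\begin{itemize}
\item the $t_-$-semistable points of the section $\PP(\OO)$;
\item the $t_+$-semistable points of the section $\PP(\det\Vc)$;
\item the remaining points which lie over a $t$-semistable point for some $t\in[t_-,t_+]$.
\end{itemize}
Scaling $Q$ acts nontrivially on $\det\Vc$. So by Lemma~\ref{lem: stabiliser}, $\Ms$ is a separated Deligne--Mumford stack, proper over $N_0$.

Two circles act on $\Ms$. The circle $S$ scales the summand $\det\Vc$ with weight $-1$, and the circle $U$ scales $\varphi$. We write $z$ for the equivariant parameter of $S$, and $y$ for the standard character of $U$.

\begin{proposition}\label{prop: fixed}
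The fixed locus $\Ms^S$ is the disjoint union of:
\begin{enumerate}[(a)]
\item the bundle $\PP\times\Fl$ over $\DT$, with normal weight $-z$;
\item the bundle $\PP\times\Fl$ over $\PT$, with normal weight $z$;
\item for each $J$ with $|J|=k>0$, a $\mu_k$-gerbe over a bundle on $P_k$ with fibre $\Fl(\CC^{v-k})\times\Fl(\CC^k)$;
\item a locus $W_\infty$ of split decorated pairs $F'\oplus Q$ for which $w$ kills $Q$.
\end{enumerate}
On (c) and (d), $S$ acts by scaling the summand $Q$ with weight $1/\operatorname{length}Q$. At a point of (a), (b) or (c), the only Higgs field with $w\circ\varphi=0$ is zero.
\end{proposition}

\begin{proof}
For $t=t_-$, condition \eqref{eqn: stability} says that there are no quotients. This means that $s$ is surjective, which forces $\varphi=0$. For $t=t_+$ it says that there are no subobjects. As $\im\varphi\otimes\omega^{-1}$ is invariant, this means that $\varphi=0$ and $\Tors F=0$. The other fixed points lie over the split pairs of Lemma~\ref{lem: stabiliser}. Those with $\epsilon=0$ form (d).

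Suppose $t=t_{J,1}$. Then $\lambda=0$, the covector $w$ kills $F'$, and all $\theta_i+t$ are positive. So $w$ kills no subobject. Hence $\varphi=0$ and $\Tors F'=0$, and $w$ kills no nonzero subsheaf of $Q$. Conversely, assume these conditions. Then every subobject lies in $Q$, and every quotient with $\epsilon=1$ surjects onto $Q$. So \eqref{eqn: stability} holds for all flags on the two summands.

The condition on $w$ says that it generates the linear dual of $Q\otimes L\otimes\omega$ as a module. In families this gives
\begin{equation}\label{eqn: QY} Q=Q_Y\otimes\OO_\PP(1),\qquad Q_Y=\OO_Y^{\ast}\otimes(L\otimes\omega)^{-1},\end{equation}
for a subscheme $Y\subseteq\Xc^\circ$ of length $k$. The coordinate on the $\PP^1$-bundle trivialises $\det\Vc$. This prescribes the $k$th power of $\OO_\PP(1)$ and produces the gerbe.
\end{proof}

\section{Localisation with ends}\label{sec: ends}

\noindent This section is topological and does not depend on the previous one. We retain the circles $S$ and $U$, and write $\Cc$ for the sheaf of smooth complex-valued functions.

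\begin{definition}
A \textbf{chart} consists of a Hausdorff complex orbifold $\As$ with a holomorphic action of $S\times U$, smooth equivariant Hermitian bundles $E$ and $G$, and $S$-invariant smooth sections
\[ a\in\Gamma(E),\qquad \sigma\in\Gamma(E^\vee),\qquad\psi\in\Gamma(G),\]
subject to the following conditions.
\begin{enumerate}
\item The sections $a$ and $\psi$ are $U$-invariant, $\sigma$ is homogeneous of weight one, and $\sigma(a)=0$.
\item There are coherent ideals $\mathcal{I}\subseteq\mathcal{J}$ such that the components of $a$ generate $\mathcal{I}\Cc$, and those of $a$ and $\sigma$ together generate $\mathcal{J}\Cc$.
\end{enumerate}
It is a chart \textbf{for} the analytic substack $\Ms$ cut out by $\mathcal{J}$.
\end{definition}

Let $\sigma^\dagger\in\Gamma(E)$ be the metric dual of $\sigma$. It is orthogonal to $a$, so the section
\[ \varsigma=(a+\sigma^\dagger,\psi)\in\Gamma(E\oplus G)\]
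has zero set $\Xi=\Ms\cap\{\psi=0\}$. Put $\TT=T\As-E-G$. On the $S$-fixed locus, a superscript $j\in\mathbb{Q}$ denotes a weight space. For an open and closed $W\subseteq\Ms^S$, let
\[ [W]^\varsigma=e\bigl((E\oplus G)^\fix,\varsigma\bigr)\cap[\As^S] \]
be the localised Euler class, taken in the Borel--Moore homology of $\Xi\cap W$.

\begin{theorem}\label{thm: ends}
Suppose that $\Ms^S=W_c\sqcup W_\infty$, and that there is a compact invariant $K\subseteq\Ms$ containing $W_c$ and $\Ms^U$, such that:
\begin{enumerate}[(i)]
\item $\Xi\setminus K\subseteq W_\infty$, and at each $x\in\Xi\setminus K$ the restriction of $d\psi$ to the moving part of the Zariski tangent space $T_x\Ms$ is complex-linear and injective;
\item for each $j>0$, the virtual bundle $\TT^j+(\TT^{-j})^\vee\otimes y$ on $W_\infty$ has rank zero and vanishing $U$-equivariant first Chern class.
\end{enumerate}
Let $\alpha\in H^\star_{S\times U}(\Ms)$ have degree $2(\rk\TT-1)$, and suppose that $\alpha|_{W_\infty}$ does not involve $z$. Then, in $S$-equivariant cohomology,
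\[ \int_{[W_c]^\varsigma}\frac{\alpha}{e(\TT^\mov)}=0.\]
\end{theorem}

\begin{proof}
Shrink $\As$ around $\Ms$ so that $\alpha$ and the decomposition of the fixed locus extend. Let $\As_\infty\subseteq\As^S$ be the part containing $W_\infty$, let $N$ be its normal bundle, and put $\mathcal{E}=E\oplus G$. For $j>0$ put $N_j=N^j\oplus\overline{N^{-j}}$, and define $\mathcal{E}_j$ similarly. The normal derivative of $\varsigma$ is $S$-equivariant, so it consists of complex-linear maps
\[ \mathcal{D}_j\colon N_j\to\mathcal{E}_j.\]

\emph{Step 1: the $\mathcal{D}_j$ are invertible on $\Xi\setminus K$.} By condition (2) on a chart, $da$ and $d\sigma$ are complex-linear along $\Ms$, with common kernel $T_x\Ms$. Expanding $\sigma(a)=0$ to second order shows that $da(u)$ and $d\sigma(u)^\dagger$ are orthogonal for each tangent vector $u$. So the kernel of $d\varsigma$ is the kernel of $d\psi$ on $T_x\Ms$. Thus $\mathcal{D}_j$ is injective by (i), and bijective by the rank condition in (ii). We obtain localised first Chern classes of $\mathcal{E}_j-N_j$, which we denote
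\[ \kappa_j\in H^2_{K}(\Xi\cap W_\infty).\]

\emph{Step 2: capping off the ends.} Choose a proper smooth function $r\colon\As_\infty\to[0,\infty)$ and a large regular value $R$. Replace $\As$ by a small invariant neighbourhood of $\Xi$. Away from $K$ this is a disc bundle in $N$. Near $r=R$, deform $\varsigma$ linearly to $(\varsigma|_{\As_\infty},\mathcal{D})$. Since $\mathcal{D}$ is invertible there, no new zeros appear if the discs are small.

Now discard the part of $\As$ over $\{r>R\}$. In its place glue the oppositely oriented disc bundle of $N$ over $\{r\leq R\}$. Equip this cap with the bundle $\mathcal{E}^\fix\oplus N$, glued to $\mathcal{E}$ by $\mathcal{D}$, and with the section given by $\varsigma|_{\As_\infty}$ and the tautological section of $N$. The result is an oriented $S$-orbifold with an oriented bundle and an invariant section whose zero set is compact. The class $\alpha$ extends by pulling back along the folding map to $\As$.

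The equivariant integral of $\alpha$ against the Euler class of this section has negative degree, so it vanishes. Apply the Atiyah--Bott--Berline--Vergne formula. The locus $W_c$ contributes the integral in the statement. The other fixed locus is the double of $\{r\leq R\}$. Its Euler cycle has real dimension $\deg\alpha+2$, and on it $\alpha$ does not involve $z$. So only first Chern classes contribute. In weight $j$, the difference between the glued bundle and the normal bundle is trivialised on the cap, and its first Chern class is $\kappa_j$. The contribution is therefore a linear combination of the numbers
\begin{equation}\label{eqn: end term} \int_{[W]^\varsigma}\alpha\,\kappa_j,\qquad W\subseteq W_\infty\text{ open and closed}.\end{equation}
We show that these vanish by lifting them to $U$-equivariant integrals.

\emph{Step 3: the cycle $[W]^\varsigma$ is equivariant.} Consider the deformation of $\As^S$ to the normal cone of the ideal $\mathcal{I}$, with parameter $\tau$. By (2), the section $a/\tau$ extends continuously over $\tau=0$. There it is linear on the fibres of the cone and vanishes only on the vertex. It remains orthogonal to $\sigma^\dagger$. So $(a/\tau+\sigma^\dagger,\psi)$ has the same zero set for every $\tau$, and $[W]^\varsigma$ can be computed on the cone.

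Twist the action of $u\in U$ by scaling both the cone and the bundle $E$ by $u^{-1}$. As $\sigma^\dagger$ has weight $-1$, the section is now invariant. The action on its zero set is unchanged. This gives an equivariant lift of $[W]^\varsigma$.

\emph{Step 4: the classes $\kappa_j$ are equivariant and torsion.} By (i), deforming $d\psi$ linearly to its complex-linear part preserves the invertibility in Step 1. We may therefore assume that it is complex-linear. Twist the action of $u\in U$ on $N$ and $\mathcal{E}^\mov$ by the scalar $u^{-1}$ on all negative weight spaces.

The maps $da$ and $d\psi$ preserve $S$-weights, so they remain $U$-equivariant. The map $(d\sigma)^\dagger$ is antilinear, exchanges the weights $j$ and $-j$, and has weight $-1$ for the untwisted action. It is therefore equivariant for the twisted action. So $\kappa_j$ lifts to a class $\tilde\kappa_j\in H^2_{U,K}(\Xi\cap W_\infty)$.

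Forgetting supports sends $\tilde\kappa_j$ to minus the Chern class in (ii), which is zero. Hence $\tilde\kappa_j$ comes from $H^1_U(\Xi\setminus K)$. As $U$ has no fixed points on $\Xi\setminus K$, the class $\tilde\kappa_j$ is torsion over $H^\star_U(\mathrm{pt})$. The equivariant lift of \eqref{eqn: end term} is thus a torsion element of a polynomial ring, and is zero.
\end{proof}

\section{Wall-crossing in families}

\noindent We construct a chart for the master space $\Ms$ and apply Theorem~\ref{thm: ends}.

\subsection{The ambient orbifold} Embed $\Mf$ as a closed substack of a smooth linearised quotient stack $\Af_0=[R_0/\mathrm{GL}_N]$ to which $\Vc$ and $\Vc'$ extend. This is achieved by equivariantly embedding their frame bundles. Put $H=\mathcal{H}om(\Vc,\Vc')$. Since $F\otimes L$ is globally generated, $\Nf$ is a closed linear substack of the total space of $H|_\Mf$. So $\Ms$ is locally closed in the smooth stack
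\[ \Af=H\times_{\Af_0}\PP\times_{\Af_0}\Fl\times_{\Af_0}\PP(\OO\oplus\det\Vc)=[R/\mathrm{GL}_N].\]
This need not be separated near $\Ms$, so we pass to an \'etale neighbourhood.

Choose an $(S\times U)$-invariant Hermitian metric on the tautological rank $N$ bundle over the separated stack $\Ms$. It is an equivariant map $m$ from the preimage of $\Ms$ in $R$ to the space of positive Hermitian matrices. Extend $m$ smoothly to a neighbourhood, and average over $\mathrm{U}_N\times S\times U$. Near the preimage of $\Ms$ it is a submersion along the $\mathrm{GL}_N$-orbits. After shrinking, $\As=[m^{-1}(1)/\mathrm{U}_N]$ is therefore a Hausdorff orbifold which is \'etale over $\Af$. It inherits a complex structure and contains $\Ms$ as a closed substack.

\subsection{The sections $a$ and $\sigma$} Let $\mathcal{I}$ denote the ideal of $\Mf$ in $\Af_0$, and also its pullback to $\As$.

\begin{lemma}\label{lem: smooth presentation}
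After shrinking $\As$ around $\Ms$, there exist a smooth bundle $E'$, a section $a$, and a map $b\colon E'\to H^\vee$, all equivariant, such that:
\begin{enumerate}
\item the components of $a$ generate $\mathcal{I}\Cc$, and $b(a)=0$;
\item modulo $\mathcal{I}\Cc$, the cokernel of $b$ is the quotient $h^2(\mathbb{E}^\vee)\otimes\Cc$ of $H^\vee\otimes\Cc$;
\item $T\Af_0-E'+H^\vee=\TT_\Mf$ in the equivariant topological $K$-theory of $\Ms$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the resolution property, the obstruction theory is represented by a map of complexes
\[ [E^{-2}\to E^{-1}\to E^0\to E^1]\longrightarrow[\mathcal{I}/\mathcal{I}^2\to\Omega_{R_0}\to\mathfrak{gl}_N^\vee]\]
with the $E^i$ locally free. Its cone is exact in degrees $\geq-1$. So $C^0=\ker(E^1\oplus\Omega_{R_0}\to\mathfrak{gl}_N^\vee)$ is locally free, and the sequence
\[ E^{-1}\to E^0\oplus\mathcal{I}/\mathcal{I}^2\to C^0\to0\]
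is exact. After adding an acyclic summand in degrees $-1$ and $0$, we may assume that $E^0\to C^0$ is surjective. Let $C^1$ be its kernel.

Now pull back to $\As$ and tensor with $\Cc/\mathcal{I}\Cc$. By partitions of unity, locally free modules over this sheaf are projective. They extend to smooth bundles on a neighbourhood, by lifting idempotents. All the choices below can be made equivariant by averaging.

Split $E^0=C^1\oplus C^0$. Then $E^{-1}$ surjects onto $C^1\oplus\mathcal{I}/\mathcal{I}^2$. Let $E_1^\vee$ be the kernel of the map to $C^1$. It is locally free, contains the image of $E^{-2}$, and surjects onto $\mathcal{I}/\mathcal{I}^2$. Extend it, and lift the surjection to a section $a_1$ of $E_1$. By Nakayama's lemma the components of $a_1$ generate $\mathcal{I}\Cc$.

Put $E_2=(E^{-2})^\vee$ and extend the differential to $b_1\colon E_1\to E_2$. The components of $b_1(a_1)$ lie in $\mathcal{I}^2\Cc$. We can therefore alter $b_1$ by a map with entries in $\mathcal{I}\Cc$ to achieve $b_1(a_1)=0$, first locally and then by a partition of unity.

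Finally, lift the surjection $H^\vee\to h^2(\mathbb{E}^\vee)$ to a map $g\colon H^\vee\to E_2$. Let $E'$ be the kernel of the surjection $(b_1,-g)\colon E_1\oplus H^\vee\to E_2$. Take $a=(a_1,0)$, and let $b$ be the second projection. The three properties follow from the construction.
\end{proof}

Let $\xi$ be the tautological section of $H$ on $\As$. Put
\[ E=E'\oplus\Vc(-1),\qquad \sigma=(\xi\circ b,\ w\circ\xi)\in\Gamma(E^\vee),\]
where the twist is by $\OO_\PP(-1)$, and view $a$ as a section of $E$. Then $\sigma(a)=0$. By Proposition~\ref{prop: obstruction}, the sections $a$ and $\xi\circ b$ cut out the preimage of $\Nf$. So $a$ and $\sigma$ together generate the ideal of $\Ms$.

\subsection{The section $\psi$} Let $G=T_{\Fl}$ be the relative tangent bundle of the flag bundle. Let $W_c$ be the union of the loci (a)--(c) of Proposition~\ref{prop: fixed}.

\begin{lemma}\label{lem: psi}
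There exist an invariant section $\psi$ of $G$ and a compact set $K$ satisfying hypothesis (i) of Theorem~\ref{thm: ends}.
\end{lemma}

\begin{proof}
The preimage $K_0\subseteq\Ms$ of the vertex $Z\subseteq N_0$ is compact, and contains $W_c$ and $\Ms^U$. Regard $(F,\varphi)$ as a sheaf on the total space of $\omega$. Outside $K_0$ the Higgs field is not nilpotent, so this sheaf has a nonzero zero-dimensional summand off the zero section. The projector onto that summand extends holomorphically to nearby points of $\Ms$.

Combine these local projectors, together with the zero endomorphism on a relatively compact neighbourhood of $K_0$, by a partition of unity. Then average over $S\times U$. We obtain a smooth family of endomorphisms $\Psi$ of $F$ with three properties. It vanishes on the nilpotent summand. It acts by a nonnegative real scalar on the summand at each point off the zero section. It is nonzero outside a compact invariant set $K\supseteq K_0$.

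Let $\psi$ be the vertical vector field on $\Fl$ induced by $\Psi$, extended invariantly to $\As$. Note that $\Psi$ commutes with $\varphi$ and that $\Psi s=0$. Also $w\Psi=0$, because $\varphi$ is invertible on the image of $\Psi$.

Take $x\in\Xi\setminus K$. Then $\Psi$ preserves the flag, so it generates automorphisms of the decorated pair. By Lemma~\ref{lem: stabiliser} we have $x\in W_\infty$, and $\Psi$ is a positive multiple of the projector onto $Q$. In particular $Q$ and $F'$ have disjoint supports in the total space of $\omega$, and $\varphi$ is invertible on $Q$.

It follows that every deformation and every automorphism over $B$ of $(F,s,\varphi,[w:\lambda])$ respects the splitting. Hence the moving part of $T_x\Ms$ is $T_\Fl^\mov$. Along the fibre of $\Fl$ through $x$, the eigenvalues of $\Psi$ are $S$-invariant functions, so their derivatives vanish in moving directions. Thus $d\psi$ acts on $T_\Fl^\mov$ by the commutator with $\Psi(x)$. This is a nonzero scalar on each of the two weight spaces.
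\end{proof}

\subsection{The normal complex} Set
\[ \TT'=\TT_\Mf+T_\PP-\Vc(-1)+T_{\PP^1}. \]
By Lemma~\ref{lem: smooth presentation}(3), the virtual tangent bundle of our chart is $\TT=\TT'+H\otimes y-H^\vee$.

On a split pair write $I=I'\oplus Q[-1]$, with $Q$ of length $k$, and let $\Vc_Q$ and $\Vc'_Q$ be the corresponding summands of $\Vc$ and $\Vc'$. By Serre duality, the moving part of $\TT_\Mf$ is
\begin{equation}\label{eqn: moving} \RHom(I',Q)-\RHom(I',Q\otimes\omega)^\vee.\end{equation}
Both complexes have rank $k$, since $I'$ has rank one.

\begin{lemma}\label{lem: index}
Hypothesis (ii) of Theorem~\ref{thm: ends} holds.
\end{lemma}

\begin{proof}
The terms involving $H$ cancel in $\TT^j+(\TT^{-j})^\vee\otimes y$, so we may replace $\TT$ by $\TT'$. On $W_\infty$ the bundle $\OO_\PP(1)$ has weight zero, and the only moving weights are $\pm j$ with $j=1/k$. By \eqref{eqn: moving},
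\[ \TT'^{\,j}=\RHom(I',Q)-\Vc_Q(-1),\qquad -(\TT'^{\,-j})^\vee=\RHom(I',Q\otimes\omega)-\Vc'_Q(-1).\]
Both have rank zero, and both are pulled back along the $U$-invariant map which forgets $\varphi$. It suffices to show that their determinants are isomorphic on the target of that map.

A local trivialisation of $\omega$ near the support of $Q$ gives such an isomorphism. Changing the trivialisation by a unit $f$ multiplies it by the ratio of the determinants of $f$ on $\RHom(I',Q)$ and on $\Vc_Q$. Filtering $Q$ by skyscrapers $\OO_{x_i}$ shows that at each point both determinants equal $\prod_i f(x_i)$. So the local isomorphisms glue to a topological isomorphism.
\end{proof}

This cancellation is the purpose of the covector $w$.

\subsection{The formula}

\begin{definition}\label{def: neutral}
Let $\mathfrak{S}$ be the stack of split pairs $(F'\oplus Q,s)$ in $\Mf$, with $s\in F'$. Scaling $Q$ gives a morphism $\mathfrak{S}\times B\Gm\to\Mf$. A class $\alpha\in H^\star(\Mf)$ is \textbf{neutral} if its pullback comes from $\mathfrak{S}$. We restrict such a class to $P_k$ along $(F',s,Y)\mapsto F'\oplus Q_Y$, with $Q_Y$ as in \eqref{eqn: QY}.
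\end{definition}

\begin{theorem}[Theorem~\ref{thm: B}]\label{thm: family}
In the setting of Section~\ref{sec: setup}, the stacks $P_k$ are proper and Deligne--Mumford of virtual dimension $d$. For every neutral $\alpha\in H^{2d}(\Mf)$,
\[ \int_{[\DT]^\vir}\alpha=\sum_{k\geq0}\int_{[P_k]^\vir}\alpha.\]
\end{theorem}

\begin{proof}
Properness follows from Proposition~\ref{prop: fixed}, as $W_c$ is closed in $K_0$. We have $\rk\TT=d+v'+1$, and $\alpha h^{v'}$ does not involve $z$ on $W_\infty$. By Lemmas~\ref{lem: psi} and~\ref{lem: index}, Theorem~\ref{thm: ends} applies to $\alpha h^{v'}$.

We first make the contributions algebraic. On the part of $\As^S$ containing $W_c$, the section $a+\sigma^\dagger$ already has compact zero set. So $\psi$ contributes the ordinary Euler class of $T_\Fl^\fix$. Write $\sigma=\iota(\xi)$ for the bundle map $\iota\colon H\to E^\vee$ which defines it. By the last sentence of Proposition~\ref{prop: fixed}, $\iota$ is injective near $W_c$. Hence $E=\ker\iota^\vee\oplus\overline{H}$. The section $a$ lies in the first summand. The section $\sigma^\dagger$ lies in the second, and cuts out $\{\xi=0\}$ transversally.

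On $\As^S\cap\{\xi=0\}$ the components of $a$ generate the ideal of $W_c$. Deforming to the normal cone, as in Step 3 above, shows that the localised Euler class of $a$ is the right-hand side of \eqref{eqn: Siebert} for the virtual tangent bundle $(\TT'+T_\Fl)^\fix$. Denote it by $[W_c]^\vir$. Replacing $\overline H$ by $H$, in the fixed and moving parts together, introduces the sign $(-1)^{\rk H}$. This sign is the same on every component. Therefore
\begin{equation}\label{eqn: sum} \int_{[W_c]^\vir}\frac{\alpha\, h^{v'}\,e(T_\Fl^\fix)}{e(\TT'^{\,\mov})}=0.\end{equation}

On the loci (a) and (b), the class $[W_c]^\vir$ is the product of $e(\Vc(-1))$ with the pullback of the virtual class of $\DT$ or $\PT$. The flag variety has Euler characteristic $v!$, and $e(\Vc(-1))h^{v'}$ has integral $(-1)^v$ on the fibres of $\PP$. Since $\alpha$ has top degree on the base, these loci contribute
\[ -\frac{(-1)^v\,v!}{z}\int_{[\DT]^\vir}\alpha\qquad\text{and}\qquad\frac{(-1)^v\,v!}{z}\int_{[\PT]^\vir}\alpha.\]

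On a locus of type (c) use \eqref{eqn: QY}. Here $h$ has weight $z/k$. The fixed part of $\TT'$ is
\[ T_B+\RHom(I',I')_0[1]+\bigl(\pi_\star\OO_Y-(\pi_\star(\OO_Y\otimes\omega))^\vee-\RHom(\OO_Y,\OO_Y)\bigr).\]
The bracket is the virtual tangent bundle of the Hilbert scheme of points, of rank zero. So $[W_c]^\vir$ is the pullback of $[P_k]^\vir$, which has dimension $d$. By neutrality, $\alpha$ is pulled back from $P_k$.

The class $\alpha\,e(T_\Fl^\fix)$ now has top degree, so only the ranks and weights of the remaining factors matter. The class \eqref{eqn: moving} contributes $(-1)^k$. The moving part of $T_\PP$ has rank $(v'-k)+(v+1)$ and weight $z/k$. That of $\Vc(-1)$ has rank $v-k$ and weight $-z/k$. Hence $h^{v'}/e(\TT'^{\,\mov})$ may be replaced by
\[ (-1)^k\,\frac{(z/k)^{v'}\,(-z/k)^{v-k}}{(z/k)^{v'+v-k+1}}=(-1)^v\,\frac{k}{z}.\]
The gerbe has degree $1/k$, the flag varieties contribute $k!\,(v-k)!$, and there are $\binom{v}{k}$ sets $J$. So the loci of type (c) with $|J|=k$ contribute
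\[ \frac{(-1)^v\,v!}{z}\int_{[P_k]^\vir}\alpha.\]
Substituting into \eqref{eqn: sum} proves the formula.
\end{proof}

\begin{remark}
Classes pulled back from $Z$ are neutral. So Theorem~\ref{thm: family} includes an identity between the pushforwards of the virtual cycles to $H_\star(Z)$.
\end{remark}

\section{The logarithmic correspondence}

\noindent We return to the pair $(X|D)$. In $P_k$ the stable pair and the points live on a common expansion, and it remains to separate them.

\subsection{Compatible families}\label{sec: compatible} Fix $\beta$ and $n$. For each of the finitely many $k\geq0$ with $\PT_{\beta,n-k}$ nonempty, choose projective families $\Delta'_k$ for $\PT_{\beta,n-k}$ and $\Delta''_k$ for $\DT_{0,k}$. The latter parametrises finite sets of vertices. Let $B'_k$ and $B''_k$ be their Artin fans.

The operation $(\Gamma',\Gamma'')\mapsto\Gamma'\cup\Gamma''$ is piecewise linear and finite-to-one, so it is injective on each domain of linearity. By Theorem~\ref{thm: MR}(1) and Lemma~\ref{lem: refine}, we can therefore choose a projective family $\Delta$ for $\DT_{\beta,n}$ with the following properties for each $k$.
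\begin{itemize}
\item There is a subdivision $\Delta_k$ of $\Delta'_k\times\Delta''_k$, with finite index sublattices, such that taking unions maps each of its cones isomorphically onto a cone of $\Delta$.
\item Over $\Delta_k$, the subdivision $\overline\Upsilon$ refines $\overline\Upsilon{}'_k$.
\end{itemize}
The Artin fan $B_k$ of $\Delta_k$ is then \'etale over $B$. It is also proper, birational and of Deligne--Mumford type over $B'_k\times B''_k$.

Let $\Xc^\circ\subseteq\Xc$ be the complement of the double and boundary divisors of the fibres. The fibres of $\Xc$ have at worst double points, so we are in the setting of Section~\ref{sec: setup}. We check assumption (ii) there. A subscheme with shadow $(C,\zeta)$ satisfies the $\operatorname{Tor}$ condition if and only if $C$ does. It meets a stratum if and only if $C$ or $\zeta$ does. It is a tube along a component if and only if $C$ is a tube there and $\zeta$ misses the component. So Theorem~\ref{thm: family} applies to $\DT_{\beta,n}$, one Hilbert polynomial at a time.

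The evaluation map depends only on the pair near the boundary divisors. It therefore extends to $\Mf$, and is unchanged by adding a summand $Q$. The same holds for primary insertions. Indeed $\ch_2(Q)=0$ in cohomology with supports, since $Q$ is supported in fibrewise codimension three in a smooth family. Hence
\[ \alpha=\ev^\star\delta\cdot\prod_i\tau_0(\gamma_i)\]
is neutral, and its restriction to $P_k$ is the same insertion applied to $F'$.

\begin{proposition}\label{prop: product}
We have
\[ \int_{[P_k]^\vir}\alpha=\int_{[\PT_{\beta,n-k}]^\vir}\alpha\ \cdot\int_{[\DT_{0,k}]^\vir}1.\]
\end{proposition}

\begin{proof}
Put $P'_k=(\PT_{\beta,n-k}\times\DT_{0,k})\times_{B'_k\times B''_k}B_k$. Its virtual class pushes forward to the product of the two virtual classes, by the pushforward formula for proper birational base change \cite{HerrWise}. We show that $P'_k\cong P_k$.

Over $B_k$ there is a toroidal modification $\rho\colon\Xbar\to\Xbar{}'_k$ of flat families, with $R\rho_\star\OO=\OO$. Over $\Xc'_k$ it only inserts $\PP^1$-bundles along the divisors. So the pullback of a transverse pair agrees with its derived pullback, satisfies the $\operatorname{Tor}$ condition, and is a tube along the new components. Also over $B_k$, the family $\Xc''_k$ is the open substack of $\Xc^\circ$ corresponding to the vertices of $\Gamma''$.

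Pull back the pair and include the subscheme of points. The components which are not tubes for the resulting object are those indexed by the vertices of $\Gamma'\cup\Gamma''$. So the object is stable, and we obtain a morphism $P'_k\to P_k$ over $B$. Since $R\rho_\star\OO=\OO$, this morphism identifies the obstruction theories. It is therefore \'etale, and it matches the virtual classes. It matches the insertions as well.

Both stacks are representable over $B$, so it remains to check bijectivity on geometric fibres. Take $(F',s,Y)\in P_k$ over a point of $B$, and let $t$ lie in the interior of the corresponding cone. Let $\Gamma''$ be the set of vertices of $\Upsilon_t$ whose components meet $Y$. Let $\Gamma'$ be the subcomplex of strata met by $F'$, with the vertices along which $F'$ is a tube erased. Stability says exactly that $\Gamma_t=\Gamma'\cup\Gamma''$.

The pair descends to a transverse pair on $X_{\Gamma'}$ which is nowhere a tube. So $(\Gamma',\Gamma'')$ is a point of $\Delta'_k\times\Delta''_k$, and it selects a unique lift of our point to $B_k$. Over that lift, $F'$ is the pullback of a unique stable pair on $\Xc'_k$, and $Y$ is a stable subscheme of $\Xc''_k$. This is the unique preimage.
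\end{proof}

The last paragraph also shows that $P_k$ is empty whenever $\PT_{\beta,n-k}$ is.

\subsection{Conclusion}

\begin{theorem}[Theorem~\ref{thm: A}]\label{thm: log}
For every simple normal crossings threefold pair $(X|D)$ and all $\beta,\gamma,\delta$,
\[ \mathsf{Z}_{\DT}(X|D;\beta,\gamma,\delta)=\mathsf{Z}_{\PT}(X|D;\beta,\gamma,\delta)\cdot \mathsf{Z}_{\DT}(X|D;0).\]
\end{theorem}

\begin{proof}
Fix $n$ and use the families of Section~\ref{sec: compatible}, as Theorem~\ref{thm: MR}(3) allows. Theorem~\ref{thm: family} and Proposition~\ref{prop: product} give
\[ \int_{[\DT_{\beta,n}]^\vir}\alpha=\sum_{k\geq0}\int_{[\PT_{\beta,n-k}]^\vir}\alpha\ \cdot\int_{[\DT_{0,k}]^\vir}1.\]
This is the coefficient of $q^n$ in the desired identity.
\end{proof}

\begin{thebibliography}{MOOP11}
\footnotesize

\bibitem[AK00]{AK} D.~Abramovich and K.~Karu. Weak semistable reduction in characteristic 0. \emph{Invent. Math.} 139, 2000.

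\bibitem[AHR20]{AHR} J.~Alper, J.~Hall, and D.~Rydh. A Luna \'etale slice theorem for algebraic stacks. \emph{Ann. of Math.} 191, 2020.

\bibitem[AHLH23]{AHLH} J.~Alper, D.~Halpern-Leistner, and J.~Heinloth. Existence of moduli spaces for algebraic stacks. \emph{Invent. Math.} 234, 2023.

\bibitem[Bri11]{Bridgeland} T.~Bridgeland. Hall algebras and curve-counting invariants. \emph{J. Amer. Math. Soc.} 24, 2011.

\bibitem[CN22]{CN} F.~Carocci and N.~Nabijou. Tropical expansions and toric variety bundles. arXiv preprint, 2022.

\bibitem[CL12]{ChangLi} H.-L.~Chang and J.~Li. Gromov--Witten invariants of stable maps with fields. \emph{Int. Math. Res. Not.}, 2012.

\bibitem[HW23]{HerrWise} L.~Herr and J.~Wise. Costello's pushforward formula: errata and generalization. \emph{Manuscripta Math.} 171, 2023.

\bibitem[KL13]{KiemLi} Y.-H.~Kiem and J.~Li. Localizing virtual cycles by cosections. \emph{J. Amer. Math. Soc.} 26, 2013.

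\bibitem[KLT23]{KLT} N.~Kuhn, H.~Liu, and F.~Thimm. The 3-fold K-theoretic DT/PT vertex correspondence holds. arXiv preprint, 2023.

\bibitem[LW15]{LiWu} J.~Li and B.~Wu. Good degeneration of Quot-schemes and coherent systems. \emph{Comm. Anal. Geom.} 23, 2015.

\bibitem[MOOP11]{MOOP} D.~Maulik, A.~Oblomkov, A.~Okounkov, and R.~Pandharipande. Gromov--Witten/Donaldson--Thomas correspondence for toric 3-folds. \emph{Invent. Math.} 186, 2011.

\bibitem[MR24]{MR24} D.~Maulik and D.~Ranganathan. Logarithmic Donaldson--Thomas theory. \emph{Forum Math. Pi} 12, 2024.

\bibitem[MR25]{MR25} D.~Maulik and D.~Ranganathan. Logarithmic enumerative geometry for curves and sheaves. \emph{Camb. J. Math.} 13, 2025.

\bibitem[MR26]{MR26} D.~Maulik and D.~Ranganathan. The GW/PT conjectures for toric pairs. arXiv:2603.07772, 2026.

\bibitem[Moc09]{Mochizuki} T.~Mochizuki. \emph{Donaldson type invariants for algebraic surfaces}. Lecture Notes in Mathematics 1972. Springer, 2009.

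\bibitem[OT23]{OhThomas} J.~Oh and R.~P.~Thomas. Complex Kuranishi structures and counting sheaves on Calabi--Yau 4-folds, II. arXiv preprint, 2023.

\bibitem[PT09]{PT} R.~Pandharipande and R.~P.~Thomas. Curve counting via stable pairs in the derived category. \emph{Invent. Math.} 178, 2009.

\bibitem[STV15]{STV} T.~Sch\"urg, B.~To\"en, and G.~Vezzosi. Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes. \emph{J. Reine Angew. Math.} 702, 2015.

\bibitem[Sie99]{Siebert99} B.~Siebert. Algebraic and symplectic Gromov--Witten invariants coincide. \emph{Ann. Inst. Fourier} 49, 1999.

\bibitem[Sie04]{Siebert04} B.~Siebert. Virtual fundamental classes, global normal cones and Fulton's canonical classes. In \emph{Frobenius manifolds}, Aspects Math. E36. Vieweg, 2004.

\bibitem[ST11]{ST} J.~Stoppa and R.~P.~Thomas. Hilbert schemes and stable pairs: GIT and derived category wall crossings. \emph{Bull. Soc. Math. France} 139, 2011.

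\bibitem[Tha96]{Thaddeus} M.~Thaddeus. Geometric invariant theory and flips. \emph{J. Amer. Math. Soc.} 9, 1996.

\bibitem[Tod10]{Toda} Y.~Toda. Curve counting theories via stable objects I. DT/PT correspondence. \emph{J. Amer. Math. Soc.} 23, 2010.

\end{thebibliography}

\end{document}
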